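\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Existence and fission of monopoles]{A cutting lemma for gauge fields and its application to the existence and fission of magnetic monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The magnetic monopoles of 't Hooft and Polyakov lead to a natural variational problem: minimize the $SU(2)$ Yang--Mills--Higgs energy on $\R^3$ at given magnetic charge. Without a Higgs potential there are minimizers of every charge. With one, like charges repel, and only charge $\pm1$ is expected to survive. For every positive value of the Higgs coupling we prove that a minimizer of charge $\pm1$ exists, that no minimizer exists when the charge is large, and that the least energy per unit charge is attained. No symmetry is assumed. The proofs combine the method of the missing mass with a procedure for cutting a monopole in two, whose errors are controlled uniformly in the charge.
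\end{abstract}

\maketitle

\section{Introduction and main results}

In 1974 't Hooft \cite{tH} and Polyakov \cite{Po} found that a non-abelian gauge theory with a Higgs field contains magnetic monopoles of finite energy. When the Higgs field is massive, these objects should behave like charged drops, with a short range force that holds them together and a Coulomb force that pushes them apart. One therefore expects that
\begin{enumerate}
\item[(a)] among all fields of unit charge there is one of least energy,
\item[(b)] a monopole of large charge fissions, so that no field of least energy exists, and
\item[(c)] some monopole has the least possible energy per unit charge.
\end{enumerate}
We shall prove all three statements, for every positive value of the coupling constant. Let us first describe the model.

We identify $\mathfrak{su}(2)$ with $\R^3$, the bracket $[\cdot,\cdot]$ being the vector product. For a connection $A=(A_1,A_2,A_3)$ and a Higgs field $\Phi$, all with values in $\mathfrak{su}(2)$, put
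$$
D_i\Phi=\partial_i\Phi+[A_i,\Phi],\quad F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],\quad B_i=\tfrac12\epsilon_{ijk}F_{jk}.
$$
Given $\lambda>0$, the energy of $\Psi=(A,\Phi)$ is
$$
\E(\Psi):=\int_{\R^3}e\,dx,\qquad e:=\tfrac12\left(|B|^2+|D\Phi|^2+\lambda w^2\right),\qquad w:=\tfrac12(1-|\Phi|^2).
$$
A \emph{configuration} is a pair $\Psi\in H^1_{\rm loc}(\R^3)$ of finite energy. Its magnetic field $b$, charge density $\rho$ and charge $q$ are
$$
b_i:=\Phi\cdot B_i,\qquad 4\pi\rho:=\Div b=B_i\cdot D_i\Phi,\qquad q(\Psi):=\int_{\R^3}\rho\,dx .
$$
These quantities are gauge invariant, and $q$ is an integer \cite{Gr}. We study
$$
E(N):=\inf\{\E(\Psi):\ q(\Psi)=N\},\qquad N\in\Z .
$$
Every charge occurs, $E(0)=0$, and $E(-N)=E(N)$ because $\Phi\mapsto-\Phi$ reverses the charge. Since $4\pi|\rho|\le e$, one has Bogomolny's bound $E(N)\ge4\pi|N|$.

The following is known. For $\lambda=0$, with the boundary condition $|\Phi|\to1$, Bogomolny's bound is attained for every $N$, by the explicit solution of Prasad and Sommerfield if $N=1$ and by a theorem of Taubes in general; see \cite{JT}. For $\lambda>0$ a solution of charge one was obtained by minimizing among spherically symmetric fields \cite{TFS}, which says nothing about $E(1)$. Asymptotic and numerical calculations indicate that like monopoles repel when $\lambda>0$, and it is expected that $E(N)$ is attained only for $|N|\le1$; see \cite{JT,KKT,MS} and the recent study \cite{Su}. We know of no published proof of (a), (b) or (c) for general $\lambda>0$.

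Our results are as follows (see Theorems \ref{exist} and \ref{fission} and Corollary \ref{best}).
\begin{enumerate}
\item[(a)] $E(1)$ and $E(-1)$ have minimizers.
\item[(b)] There is an $N_c=N_c(\lambda)<\infty$ such that $E(N)$ has no minimizer for $|N|>N_c$.
\item[(c)] There is a configuration $\Psi_*$ of positive charge such that $E(N)/N\ge\E(\Psi_*)/q(\Psi_*)$ for all $N\ge1$.
\end{enumerate}
We also show that
\begin{enumerate}
\item[(d)] for every $N\geq 1$, $E(N)$ is the total energy of finitely many minimizers whose charges are positive and add up to $N$.
\end{enumerate}
We do \emph{not} prove that $N_c=1$, nor that the minimizer in (a) is spherically symmetric.

\medskip

Our guide is the treatment of Gamow's liquid drop model by Frank and Lieb \cite{FL}. They use the pulling back idea of \cite{Li} to find a non-zero limit of a minimizing sequence, and they regard the mass that is missing from this limit as a competitor in its own right. Combining this with the non-existence of large drops \cite{KM,LO}, they obtain the analogue of (c). (The exact threshold for drops has since been found by Chodosh and Gianocca \cite{CG}.) Here the role of the missing mass is played by missing magnetic charge.

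Two features of monopoles have no counterpart for drops. The first is that charge has a sign, so a sequence of charge one might split into pieces of charges $2$ and $-1$. We exclude this by means of the Coulomb attraction. The second is more serious. Any piece of a set is again a set, but a piece of a gauge field is not a competitor. It must be closed off, and the long range field of the other piece must be removed from the inside of its cores, where the equations are non-linear. Section \ref{sec:cut} provides tools for this, and the main work in the proof of (b) is to use them with errors $o(N^2)$.

Several ingredients come from elsewhere. Optimizing the Higgs field first and then following clusters of charge goes back to Taubes \cite{Ta}. The maximum principle in Lemma \ref{decay} is that of Jaffe and Taubes \cite{JT}. The abelian projection in Lemma \ref{cut} is 't Hooft's \cite{tH}, and extension over a skeleton is a standard device for sphere-valued maps. Averaging over cutting planes is the argument of Frank, Killip and Nam \cite{FKN} for drops.

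Throughout, $\B_r(x)$ is an open ball. The constants $C,c,\kappa>0$ depend only on $\lambda$, unless we say otherwise, and $C_M$ depends also on $M$.

\section{Compactness up to translations and gauge transformations}

We use two theorems of Uhlenbeck \cite{Uh}; see also \cite{We}.
\begin{enumerate}
\item[(U1)] For every $M$ there is an $r>0$ such that, if $\int_{\B_1(x)}|B|^2\le M$, then in a suitable gauge on $\B_r(x)$ one has $\Div A=0$ and $\|A\|_{H^1}\le C_M$.
\item[(U2)] A sequence of $H^1_{\rm loc}$ connections on $\R^3$ with curvatures bounded in $L^2$ has a subsequence that converges weakly in $H^1_{\rm loc}$ after $H^2_{\rm loc}$ gauge transformations.
\end{enumerate}
We call a configuration \emph{relaxed} if $|\Phi|\le1$ and
\begin{equation}\label{higgs}
D_iD_i\Phi=-\lambda w\Phi .
\end{equation}

\begin{lemma}\label{relax}
For every configuration $(A,\Phi_0)$ there is a relaxed configuration $(A,\Phi)$ with the same charge and no larger energy. If $\Psi$ is relaxed and $\E(\Psi)\le M$, then $\Phi$ is continuous, $\{|\Phi|\le1/2\}$ is covered by at most $C_M$ unit balls, and $-q(\Psi)$ is the degree of $\Phi/|\Phi|$ on large spheres.
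\end{lemma}

\begin{proof}
Fix $A$ and minimize over $\Phi$ at fixed charge. A minimizing sequence is bounded in $L^4_{\rm loc}$, hence in $H^1_{\rm loc}$, and its covariant derivatives are bounded in $L^2$. The constraint is linear in $D\Phi$ and survives the weak limit, so a minimizer exists. Since $\rho$ is a divergence, compactly supported variations preserve the charge. This gives \eqref{higgs}, and therefore
\begin{equation}\label{weq}
\Delta w=\lambda|\Phi|^2w-|D\Phi|^2 .
\end{equation}
By Kato's inequality $\max\{-w,0\}$ is subharmonic. It belongs to $L^2$, so it vanishes, and $|\Phi|\le1$.

Now let $\Psi$ be relaxed. Written out, \eqref{higgs} reads
$$
-\Delta\Phi=2[A_i,\partial_i\Phi]+[\Div A,\Phi]+[A_i,[A_i,\Phi]]+\lambda w\Phi .
$$
Local bounds on $A$ in $H^1\subset L^6$ and on the energy thus give local bounds on $\Phi$, first in $W^{2,3/2}$ and then in $H^2\subset C^{1/2}$. By (U1), $|\Phi|$ is H\"older continuous with a constant $C_M$. Hence $\int_{\B_{1/2}(x)}w^2\ge1/C_M$ whenever $|\Phi(x)|\le1/2$, and the covering follows.

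Outside a large ball put $n=\Phi/|\Phi|$. One has 't Hooft's identity
$$
n\cdot F_{ij}-n\cdot[D_in,D_jn]=\partial_i(n\cdot A_j)-\partial_j(n\cdot A_i)-n\cdot[\partial_in,\partial_jn].
$$
The vector field $f$ dual to this two-form has flux $-4\pi\deg n$, and $|b-f|\le C(w|B|+|D\Phi|^2)$ is integrable. Testing $\Div b=4\pi\rho$ with a radial cut-off at scale $R\to\infty$ gives $q=-\deg n$.
\end{proof}

The next proposition shows that all of the charge which is missing from a weak limit can be pulled back.

\begin{proposition}\label{pull}
Let $(\Psi_n)$ be relaxed configurations of charge $N\neq0$ and bounded energy. Then there are finitely many configurations $\Psi^1,\dots,\Psi^m$ of non-zero charge such that
$$
\sum_jq(\Psi^j)=N\qquad\text{and}\qquad\sum_j\E(\Psi^j)\le\liminf_{n\to\infty}\E(\Psi_n).
$$
\end{proposition}

\begin{proof}
Pass to a subsequence along which the energies converge to their lower limit. The number of balls in Lemma \ref{relax} is bounded. Along a further subsequence we can group them into clusters: there are $R$ and points $y_n^1,\dots,y_n^m$, whose mutual distances diverge, with
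$$
\{|\Phi_n|\le1/2\}\subset\bigcup_j\B_R(y_n^j).
$$
The degrees of $\Phi_n/|\Phi_n|$ on the spheres $\partial\B_{R+1}(y_n^j)$ add up to $-N$.

By (U2) and the $H^2$ bound in the preceding proof, we may assume that, after gauge transformations, $\Psi_n(\cdot+y_n^j)\rightharpoonup\Psi^j$ in $H^1_{\rm loc}$ and that the Higgs fields converge locally uniformly. The limit is relaxed and satisfies $|\Phi^j|\ge1/2$ outside $\B_R(0)$. Gauge transformations defined on a ball do not change the degree on its boundary, so $\sum_jq(\Psi^j)=N$ by Lemma \ref{relax}. The energy bound follows from lower semicontinuity on large disjoint balls. Finally, we discard the limits of charge zero.
\end{proof}

\section{Cutting and joining}\label{sec:cut}

A minimizer for $E(N)$ also minimizes with respect to $\Phi$ alone, so it is relaxed. It satisfies in addition
\begin{equation}\label{ym}
D_iF_{ij}=[\Phi,D_j\Phi].
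\end{equation}
By (U1) and elliptic regularity (see \cite[Ch.~V]{JT}) it is smooth in a suitable gauge, which we fix, and
\begin{equation}\label{reg}
\int_{\B_1(x)}e\le M\quad\text{implies}\quad e(x)\le C_M,\qquad\text{with}\ C_M\to0\ \text{as}\ M\to0 .
\end{equation}
(The bootstrap bounds $e$ and $\nabla e$ near $x$, and the last assertion follows by interpolation.)

We say that $\Psi$ is \emph{abelian} on an open set if $D\Phi=0$ and $|\Phi|=1$ there. In that case $B=b\Phi$, $e=\frac12|b|^2$ and $\Div b=0$. The size of the non-abelian part will be measured by
$$
\mu:=(1+|B|+|D\Phi|)\,|D\Phi| .
$$

\begin{lemma}\label{decay}
Let $\Psi$ be a minimizer of charge $N\ne0$. There is a non-empty set $Z\subset\Z^3$ with $\#Z\le C\E(\Psi)$ such that, whenever $\dist(x,Z)\ge1$,
\begin{equation}\label{nu}
|\Phi(x)|>\tfrac12\quad\text{and}\quad|D\Phi(x)|+w(x)\le C\nu(x),\qquad\nu(x):=\sum_{z\in Z}e^{-2\kappa|x-z|}.
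\end{equation}
Moreover, $\int\mu\le C\E(\Psi)$, and $b(x)=Nx/|x|^3+O(|x|^{-3})$ at infinity, where the last error depends on $\Psi$.
\end{lemma}

\begin{proof}
Let $Z$ consist of the $z\in\Z^3$ with $\int_{\B_2(z)}e>\epsilon_0$. By \eqref{reg}, $e$ is as small as we like on $\{\dist(x,Z)\ge1\}$ if $\epsilon_0=\epsilon_0(\lambda)$ is small, and $e\to0$ at infinity. Differentiating \eqref{higgs} and using \eqref{ym}, we find
$$
D_iD_iD_j\Phi=\lambda(\Phi\cdot D_j\Phi)\Phi+[[\Phi,D_j\Phi],\Phi]-\lambda wD_j\Phi+2[F_{ij},D_i\Phi].
$$
The scalar product of the first two terms on the right with $D_j\Phi$ is at least $\min\{1,\lambda\}|\Phi|^2|D\Phi|^2$. Together with \eqref{weq}, this shows that $u=|D\Phi|^2+w^2$ satisfies $\Delta u\ge(4\kappa)^2u$ on $\{\dist(x,Z)>1\}$ for some $\kappa>0$. By the maximum principle,
$$
u\le C\sum_{z\in Z}|x-z|^{-1}e^{-4\kappa|x-z|}
$$
there. This gives \eqref{nu}, and $Z\ne\emptyset$ since $N\neq0$. We bound $\int|D\Phi|$ by \eqref{nu} away from $Z$ and by the Schwarz inequality near $Z$, and obtain $\int\mu\le C\E(\Psi)$.

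Finally, \eqref{ym} gives $\Phi\cdot D_iF_{ij}=0$, so $|\Div b|+|\curl b|\le C|B||D\Phi|$ decays exponentially. Moreover $\int\curl b=0$, since $\curl b$ is integrable and divergence free. The Helmholtz formula for $b\in L^2$ now yields the asymptotics.
\end{proof}

The following cutting lemma makes a minimizer abelian along a system of walls. The walls are allowed to pass through its cores. By cubes and faces we mean the closed cells of the lattice $\Z^3$. A cube is \emph{good} if $|\Phi|>1/2$ on it, and \emph{bad} otherwise. For a set $\Sigma$ we put
$$
\epsilon(\Sigma):=\sum_{z\in Z}e^{-\kappa\dist(z,\Sigma)} .
$$

\begin{lemma}\label{cut}
Let $\Psi$ be a minimizer of non-zero charge. Let $\Sigma$ be a union of faces and good cubes such that $\int_{\B_4(x)}e\le M$ for all $x\in\Sigma$. Then there is a smooth configuration $\Psi'$ of the same charge, with $|\Phi'|\le1$, which is abelian on $\{\dist(x,\Sigma)<1/8\}$ and satisfies
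\begin{equation}\label{cuteq}
|b'-b|+(e'-e)_++(\mu'-\mu)_+\le C_M\,\nu\,\mathbf 1_{\{\dist(x,\Sigma)\le1/4\}} .
\end{equation}
The right side has norm at most $C_M\epsilon(\Sigma)$ in every $L^p$, $1\le p\le\infty$.
\end{lemma}

\begin{proof}
We consider only the cubes that meet $\Sigma$. On each of them $|B|+|D\Phi|\le C_M$ by \eqref{reg}, so $|A|\le C_M$ in the radial gauge about its center. For a unit vector field $n$, a bound on $|Dn|$ is thus equivalent to a Lipschitz bound in that gauge.

Put $n=\Phi/|\Phi|$ on the good cubes. Define $n$ arbitrarily at the remaining vertices, and extend it to the remaining edges and then to the remaining faces, with $|Dn|\le C_M$ along each cell. For a face this is possible because a loop of bounded length in $\mathbb S^2$ omits a cap of definite size, whose complement is bi-Lipschitz to a disk. Extend $n$ into each bad cube so that it is constant along rays from the center, in the gauge of that cube. Then $|Dn|\le C_M$ within distance $1/3$ of $\Sigma$. We mollify on a sufficiently small scale near the finitely many bad cubes and normalize. The result is a smooth unit field $n$ on a neighborhood of $\{\dist(x,\Sigma)\le1/4\}$, which equals $\Phi/|\Phi|$ wherever $\dist(x,Z)\ge4$. By \eqref{nu}, and because $\nu\ge c$ where $\dist(x,Z)\leq4$,
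$$
\theta:=|Dn|+|D\Phi|+|n-\Phi|\le C_M\min\{1,\nu\} .
$$

Let $0\le\zeta\le1$ be smooth with $|\nabla\zeta|\le C$, equal to $1$ within distance $1/8$ of $\Sigma$ and to $0$ beyond distance $1/4$. With $W_i=[n,D_in]$ we set
$$
A'=A-\zeta W,\qquad\Phi'=(1-\zeta)\Phi+\zeta n .
$$
Where $\zeta=1$ we have $\Phi'=n$ and $D'n=Dn-[W,n]=0$. Denoting by $F^\perp$ the part of $F$ orthogonal to $n$, one computes
$$
F'_{ij}=F_{ij}-\zeta F_{ij}^\perp-(\partial_i\zeta\,W_j-\partial_j\zeta\,W_i)+(\zeta^2-2\zeta)[D_in,D_jn].
$$
Hence $|B'|\le|B|+C_M\theta$ and $|n\cdot B'-n\cdot B|\le C_M\theta$. Also $|D'\Phi'|+|\Phi'-n|+w'\le C\theta$. These bounds imply \eqref{cuteq}. The $L^p$ bound follows from the triangle inequality. The charge is unchanged because $b'-b$ and its divergence are integrable.
\end{proof}

Next we add an external magnetic field $\beta$. What matters is that different vector potentials may be used on the two sides of an abelian wall, so that each potential need only be small on one block. On a convex set we shall use the potentials
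\begin{equation}\label{poincare}
\alpha(x)=\int_0^1\tau\,\beta(x_0+\tau(x-x_0))\times(x-x_0)\,d\tau,
\end{equation}
which satisfy $\curl\alpha=\beta$ if $\Div\beta=0$.

\begin{lemma}\label{add}
Let $H$ be an open slab or half-space. Let $\Psi$ be smooth on $H$, with $|\Phi|\le1$, and abelian outside a relatively closed set $S$. Let $\beta$ be a smooth divergence free field on $H$. Suppose that $S$ is covered by disjoint open sets $\Omega_j\subset H$ with $S\cap\Omega_j$ compact, and that $\alpha_j$ are smooth fields on $H$ with $\curl\alpha_j=\beta$ and
$$
|\alpha_j|+|\beta|\le\omega\quad\text{on}\ S\cap\Omega_j
$$
for some function $\omega\geq0$. Then there is a smooth $\tilde\Psi$ on $H$ that is abelian outside $S$ with magnetic field $b+\beta$, has the same charge as $\Psi$ in each $\Omega_j$, and satisfies
\begin{equation}\label{addeq}
\tilde e\le e-\tfrac12|b|^2+\tfrac12|b+\beta|^2+(\omega+\omega^2)\mu .
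\end{equation}
\end{lemma}

\begin{proof}
Fix a potential $a$ of $\beta$ on $H$ and write $a-\alpha_j=\nabla\vartheta_j$. On $H\setminus S$ let $\tilde\Psi=(A+a\Phi,\Phi)$. On $\Omega_j$ let $\tilde\Psi$ be the transform of $(A+\alpha_j\Phi,\Phi)$ under the gauge transformation $\exp(-\vartheta_j[\Phi,\cdot\,])$. Where the fields are abelian, this transformation fixes $\Phi$ and adds $\nabla\vartheta_j\,\Phi$ to the connection. The two definitions therefore agree on $\Omega_j\setminus S$.

Replacing $A$ by $A+\alpha\Phi$ leaves $D\Phi$ unchanged and replaces $B$ by $B+\beta\Phi-\alpha\times D\Phi$. Since $|\Phi|\le1$,
$$
|B+\beta\Phi|^2\le|B|^2-|b|^2+|b+\beta|^2 .
$$
The terms involving $\alpha$ contribute at most $(|B|+|\beta|)|\alpha||D\Phi|+\frac12|\alpha|^2|D\Phi|^2$ to $\tilde e$. This proves \eqref{addeq}. The charges agree because $\tilde b-b-\beta$ has compact support in $\Omega_j$.
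\end{proof}

\begin{lemma}\label{join}
Let $\Psi_1$ and $\Psi_2$ be smooth on two overlapping parallel slabs or half-spaces. Suppose that on the overlap, which is a slab, both are abelian and have the same magnetic field. Then there is a smooth pair that is gauge equivalent to $\Psi_1$ on one side of the middle plane of the overlap and to $\Psi_2$ on the other.
\end{lemma}

\begin{proof}
The overlap is contractible. In a suitable gauge each $\Psi_i$ therefore has the form $(a\,n_0,n_0)$ there, where $n_0$ is a constant unit vector and $a$ is a fixed potential of $b$. So $\Psi_1$ and $\Psi_2$ differ by a smooth gauge transformation on the overlap. Its restriction to a thinner slab extends to $\R^3$, by composition with a smooth function of the normal coordinate. Apply this extension to $\Psi_2$.
\end{proof}

Note that every smooth divergence free field on a half-space is the magnetic field of an abelian pair $(a\,n_0,n_0)$.

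\section{Application to monopoles}

\subsection{Results}

Let $\lambda>0$ be arbitrary. Our first theorem contains (a) and (d).

\begin{theorem}\label{exist}
For every $N\ge1$ there are positive integers $k_1,\dots,k_m$ with sum $N$ such that each $E(k_j)$ has a minimizer and
\begin{equation}\label{decomp}
E(N)=E(k_1)+\dots+E(k_m).
\end{equation}
In particular, $E(1)$ and $E(-1)$ have minimizers. Moreover,
\begin{equation}\label{subadd}
E(k+l)\le E(k)+E(l)\qquad\text{for all}\ k,l\in\Z,
\end{equation}
and the inequality is strict if $kl<0$.
\end{theorem}

It follows that $E(N)$ is attained whenever $E(N)<E(k)+E(N-k)$ for all $0<k<N$. By our second theorem this happens only finitely often.

\begin{theorem}\label{fission}
There is an $N_c=N_c(\lambda)<\infty$ such that $E(N)$ has no minimizer for $|N|>N_c$.
\end{theorem}

Together the two theorems give (c).

\begin{corollary}\label{best}
There is an integer $1\le N_*\le N_c$ such that $E(N_*)$ has a minimizer and
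$$
\E(\Psi)\ge\frac{E(N_*)}{N_*}\,|q(\Psi)|\qquad\text{for all configurations}\ \Psi .
$$
Moreover, $E(N_*)/N_*>4\pi$ and $E(kN_*)=kE(N_*)$ for all $k\ge1$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{best}]
The set of $k\ge1$ for which $E(k)$ is attained is finite and non-empty. Let $N_*$ minimize $E(k)/k$ over this set. The inequality follows from \eqref{decomp}, and the last identity then follows from \eqref{subadd}. A minimizer of non-zero charge has $w\not\equiv0$ by Lemma \ref{relax}, so Bogomolny's bound is strict for it.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}

We begin with Coulomb's law, in the form of an upper bound.

\begin{lemma}\label{coulomb}
Suppose that $E(k_1),\dots,E(k_m)$ have minimizers, where $k_j\ne0$, and let $t_1,\dots,t_m$ be distinct real numbers. Then, as $L\to\infty$,
$$
E\Big(\sum_jk_j\Big)\le\sum_jE(k_j)+\frac{4\pi}{L}\sum_{i<j}\frac{k_ik_j}{|t_i-t_j|}+O(L^{-3/2}).
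$$
\end{lemma}

\begin{proof}
In this proof, constants may depend on the minimizers and on the $t_j$. Apply Lemma \ref{cut} to the $j$-th minimizer, with $\Sigma$ the union of the cubes meeting $\{|x|\ge\sqrt L\}$. We obtain $\Psi_j'$, abelian outside the ball of radius $\sqrt L$, with $\E(\Psi_j')\le E(k_j)+O(e^{-\kappa\sqrt L})$ and $\int\mu_j'\le C$. By Lemma \ref{decay} and \eqref{cuteq}, uniformly in $L$,
\begin{equation}\label{tail}
\big|b_j'(x)-k_jx/|x|^3\big|\le C|x|^{-2}(1+|x|)^{-1}.
\end{equation}

Translate $\Psi_j'$ to the point $(0,0,Lt_j)$. Separate these points by horizontal planes halfway between them, and let $H_j$ be the resulting slabs and half-spaces, enlarged by one unit. On $H_j$ the field $\beta_j=\sum_{i\ne j}b_i'$ is divergence free. In the ball of radius $2\sqrt L$ about the $j$-th point it is $O(L^{-2})$, and its potential \eqref{poincare}, based at that point, is $O(L^{-3/2})$. Add $\beta_j$ to $\Psi_j'$ by Lemma \ref{add}. On the overlaps all the resulting pairs are abelian with magnetic field $\sum_ib_i'$, so Lemma \ref{join} combines them into a configuration of charge $\sum_jk_j$. By \eqref{addeq} its energy is at most
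$$
\sum_j\E(\Psi_j')+\sum_{i<j}\int b_i'\cdot b_j'\,dx+O(L^{-3/2}).
$$
By \eqref{tail}, each integral equals $4\pi k_ik_j/(L|t_i-t_j|)+O(L^{-2}\log L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
We claim that every $N\ne0$ is a sum of non-zero integers $k_j$ such that each $E(k_j)$ is attained and $\sum_jE(k_j)\le E(N)$. Suppose not. Since $E(N)\ge4\pi|N|$, there is a counterexample with least $E(N)$. Apply Proposition \ref{pull} to a minimizing sequence, which we may take to be relaxed. If $m=1$, then $\Psi^1$ is a minimizer and $N$ is no counterexample. If $m\ge2$, then $E(q(\Psi^j))<E(N)$ for each $j$. The claim therefore holds for each $q(\Psi^j)$, and by addition it holds for $N$. This is a contradiction.

Letting $L\to\infty$ in Lemma \ref{coulomb}, we see that $\sum_jE(k_j)=E(N)$. Suppose that $k_1k_2<0$. Choosing $t_1$ and $t_2$ much closer to each other than any other pair makes the coefficient of $1/L$ negative. This gives $E(N)<\sum_jE(k_j)$, which is impossible. So all $k_j$ have the sign of $N$, and \eqref{decomp} is proved. For $N=1$ it has a single term. Finally, \eqref{subadd} and its strict form follow by applying Lemma \ref{coulomb} in the same way to the union of the decompositions of $k$ and $l$.
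\end{proof}

\subsection{Proof of Theorem \ref{fission}}

Let $\Psi$ be a minimizer of charge $N\ge1$. By \eqref{subadd} and Lemma \ref{decay},
\begin{equation}\label{linear}
\E(\Psi)\le E(1)N,\qquad\|b\|_2^2+\#Z+\int\mu\,dx\le CN .
\end{equation}
We cut $\Psi$ along each plane of a parallel family. Summed over the planes, the Coulomb energy that is released is of order $N^2$, and we shall see that the cost is smaller. Let $M\ge1$ be a large constant, to be chosen in terms of $\lambda$, and assume that $N\ge M^3$.

\medskip\noindent\emph{Step 1. Splitting the magnetic field.}
Fix a smooth non-decreasing function $\chi$ with $\chi(t)=0$ for $t\le-1/16$ and $\chi(t)=1$ for $t\ge1/16$. Given $s\in\R$, put $\chi^+=\chi(x_3-s)$, $\chi^-=1-\chi^+$ and $t=|x_3-s|$.

Let $u\in L^2$ be a smooth vector field with $\Div u\in L^{6/5}$. Write $u=\nabla V+g$, where $g=Pu$ and $P$ is the orthogonal projection onto divergence free fields. Define
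$$
V^\pm:=\Delta^{-1}(\chi^\pm\Div u),\qquad u^\pm:=\nabla V^\pm+P(\chi^\pm g).
$$
The fields $u^\pm$ are smooth, $u^++u^-=u$, and $\Div u^\pm=\chi^\pm\Div u$. Writing $\chi^\pm\Div u=\Div(\chi^\pm u)-\nabla\chi^\pm\cdot u$ and using Sobolev's inequality, we get
\begin{equation}\label{upm}
\|u^\pm\|_2\le C(\|u\|_2+\|u\|_{6/5}).
\end{equation}
The field $h=u^+-\chi^+u$ belongs to $L^2$ and satisfies
$$
\Div h=-\nabla\chi^+\cdot u,\qquad\curl h=-\nabla\chi^+\times\nabla V .
$$
Below the slab $\{t\le1/16\}$ it equals $u^+$ and is harmonic. The mean value property gives the first of the following bounds. The Helmholtz formula and the Schwarz inequality give the second. For $x_3\le s-1/8$,
\begin{equation}\label{point}
|u^+|\le Ct^{-3/2}\|u^+\|_2,\qquad|u^+|\le Ct^{-1}\Big(\int_{\{|y_3-s|<1\}}\big(|u|^2+|\nabla V|^2\big)\,dy\Big)^{1/2}.
\end{equation}
The same bounds hold for $u^-$ when $x_3\ge s+1/8$.

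From now on $V$ and $g$ refer to $u=b$. We put
$$
G(s):=\|b\|_2^2-\|b^+\|_2^2-\|b^-\|_2^2\le CN .
$$
Since $\|P\chi^+g\|_2^2+\|P\chi^-g\|_2^2\le\|g\|_2^2$, we have
$$
G(s)\ge\|\nabla V\|_2^2-\|\nabla V^+\|_2^2-\|\nabla V^-\|_2^2 .
$$
The right side is a concave function of the cut-off $\chi^+$. For a sharp cut-off at height $s$ it equals $8\pi U(s)$, where
$$
U(s):=\iint_{x_3>s>y_3}\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
$$
By Jensen's inequality, $G(s)\ge8\pi\int\chi'(\tau)U(s+\tau)\,d\tau$. Since $\rho\in L^1$,
$$
\int_\R U(s)\,ds=\iint\rho(x)\rho(y)\frac{(x_3-y_3)_+}{|x-y|}\,dx\,dy ,
$$
with absolute convergence. The average of this over all directions of the $x_3$-axis is $N^2/4$, regardless of the sign of $\rho$. We can therefore choose the axis and the origin so that
\begin{equation}\label{gain}
\sum_{s\in\Z}G(s)_+\ge2\pi N^2 .
\end{equation}
The lattice and the set $Z$ will refer to these coordinates.

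\medskip\noindent\emph{Step 2. The walls.}
For $k\ge0$ put
$$
\ell=\lceil N/M^3\rceil,\qquad\ell_k=2^k\ell,\qquad T_k=4\cdot256^k\ell,\qquad r_k=\lfloor\ell_k/(8\,\#Z)\rfloor .
$$
Fix $k$ and $i\in\{1,2,3\}$. Call an integer $p$ \emph{admissible} if the energy in $\{|x_i-p|<4\}$ is at most $32E(1)M^3$ and if $|z_i-p|\ge r_k$ for all $z\in Z$. Each of the two conditions excludes at most $\ell_k/4$ integers; for the first one this follows from \eqref{linear}. In each interval $[j\ell_k,(j+1)\ell_k)$, $j\in\Z$, choose an admissible $p$ that minimizes $\sum_{z\in Z}e^{-\kappa|z_i-p|/2}$. Let $\mathcal W_k$ be the family of all the planes $\{x_i=p\}$, $i=1,2,3$, obtained in this way. It divides space into boxes with sides shorter than $2\ell_k$. Bounding each minimum by the average over at least $\ell_k/2$ admissible integers, we find
\begin{equation}\label{walls}
\sum_{\Pi\in\mathcal W_k}\sum_{z\in Z}e^{-\kappa\dist(z,\Pi)/2}\le C\,\frac{\#Z}{\ell_k}\,e^{-\kappa r_k/2}\le C_M\,e^{-c2^k/M^3}.
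\end{equation}

For $s\in\Z$ define
$$
\Sigma_s:=\{x_3=s\}\cup\bigcup_{k\ge0}\bigcup_{\Pi\in\mathcal W_k}\big(\Pi\cap\{|x_3-s|\le T_k\}\big),\qquad\epsilon_s:=\epsilon(\Sigma_s).
$$
Thus the blocks grow slowly with the distance from the cutting plane. The distance from $z$ to $\Pi\cap\{|x_3-s|\le T_k\}$ is at least $\frac12\dist(z,\Pi)+\frac12(|z_3-s|-T_k)_+$. Hence, by \eqref{walls},
\begin{equation}\label{epssum}
\sum_{s\in\Z}\epsilon_s\le C\,\#Z+C_M\sum_{k\geq0}T_k\,e^{-c2^k/M^3}\le C_MN .
\end{equation}

We say that $s\in\Z$ is \emph{regular} if
$$
\int_{\{|x_3-s|<4\}}\big(e+|\nabla V|^2\big)\,dx\le M\qquad\text{and}\qquad\epsilon_s\le N^{1/8}.
$$
By \eqref{linear} and \eqref{epssum}, at most $CN/M+C_MN^{7/8}$ integers are not regular. Since $G\le CN$,
\begin{equation}\label{irregular}
\sum_{s\ \text{not regular}}G(s)_+\le CN^2/M+C_MN^{15/8}.
\end{equation}

\medskip\noindent\emph{Step 3. Two competitors.}
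Let $s$ be regular with $G(s)>0$. Then $\|b^\pm\|_2^2\le\|b\|_2^2\le CN$. Lemma \ref{cut} applies to $\Sigma_s$, with energy bound $32E(1)M^3\geq M$, and produces a configuration $\Psi'$. By \eqref{cuteq} and \eqref{upm},
\begin{equation}\label{prime}
\E(\Psi')\le\E(\Psi)+C_M\epsilon_s,\qquad\|b'-b\|_2+\|(b'-b)^\pm\|_2\le C_M\epsilon_s .
\end{equation}
Let $G'(s)$ be defined like $G(s)$, with $b'$ in place of $b$. Then
\begin{equation}\label{gprime}
|G'(s)-G(s)|\le C_M\sqrt N\,\epsilon_s .
\end{equation}

Put $H=\{x_3<s+1/8\}$ and $\beta=-(b')^+$. Since $\Psi'$ is abelian for $t<1/8$, the field $\beta$ is divergence free on $H$, and $b'+\beta=(b')^-$ is divergence free on $\{x_3>s-1/8\}$. We estimate $b^+$ by the geometric mean of the two bounds in \eqref{point}, and $(b'-b)^+$ by the first one. Since $\epsilon_s\le N^{1/8}$, we obtain, for $N$ larger than a constant depending on $M$,
\begin{equation}\label{beta}
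|\beta|\le CKt^{-5/4}\quad\text{for}\ x_3\le s-1/8,\qquad K:=(MN)^{1/4}.
\end{equation}

Let $\Omega$ be a component of $\{x_3<s\}\setminus\Sigma_s$, and let $k$ be the least index for which $\Omega$ meets $\{t\le T_k/2\}$. A box of $\mathcal W_k$ that contains a point of this intersection lies in $\{t\le T_k\}$, so its boundary is part of $\Sigma_s$. Hence $\Omega$ lies in this box and has diameter at most $4\ell_k$. We choose a potential $\alpha_\Omega$ of the form \eqref{poincare}.

If $k\ge1$, then $T_{k-1}/2<t\le T_k$ on $\Omega$. We take any $x_0\in\Omega$, and \eqref{beta} gives
$$
|\alpha_\Omega|\le C\ell_kKT_k^{-5/4}\le CK\ell^{-1/4}(t/\ell)^{-9/8}\quad\text{on}\ \Omega .
$$
If $k=0$, then $t\le4\ell$ on $\Omega$. We take $x_0$ at height $s-8\ell$, vertically below a point of $\Omega$. The segments from $x_0$ to $\Omega$ make an angle with the horizontal that is bounded below, so
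$$
|\alpha_\Omega|\le C\int_t^\infty K\tau^{-5/4}\,d\tau\le CKt^{-1/4}\quad\text{on}\ \Omega\cap\{t\ge1/8\}.
$$
In both cases, on $\Omega\cap\{t\ge1/8\}$,
$$
|\alpha_\Omega|+|\beta|\le\omega_s:=CK(1+t)^{-1/4}(1+t/\ell)^{-7/8}.
$$

We may now apply Lemma \ref{add} to $\Psi'$ on $H$, with $S=\{x\in H:\dist(x,\Sigma_s)\ge1/8\}$. By Lemma \ref{join} we join the result to an abelian pair on $\{x_3>s-1/8\}$ with magnetic field $(b')^-$. This gives a configuration $\Psi^-$ of charge $\int_{\{x_3<s\}}\rho'$ with
$$
\E(\Psi^-)\le\int_{\{x_3<s\}}\big(e'-\tfrac12|b'|^2+(\omega_s+\omega_s^2)\mu'\big)\,dx+\tfrac12\|(b')^-\|_2^2 .
$$
Exchanging the two sides of the plane gives a configuration $\Psi^+$. The two charges are integers and add up to $N$. By \eqref{subadd},
$$
\E(\Psi)=E(N)\le\E(\Psi^+)+\E(\Psi^-)\le\E(\Psi')-\tfrac12G'(s)+\int(\omega_s+\omega_s^2)\mu'\,dx .
$$
We insert \eqref{prime} and \eqref{gprime}, and we replace $\mu'$ by $\mu$ using \eqref{cuteq} and $\omega_s+\omega_s^2\le C_M\sqrt N$. The conclusion is
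\begin{equation}\label{cost}
G(s)\le2\int(\omega_s+\omega_s^2)\mu\,dx+C_M\sqrt N\,\epsilon_s .
\end{equation}

\medskip\noindent\emph{Step 4. Summation.}
Since $\ell\le2N/M^3$, we have for every $x$
$$
\sum_{s\in\Z}\big(\omega_s(x)+\omega_s(x)^2\big)\le C\big(K\ell^{3/4}+K^2\ell^{1/2}\big)\le CN/M .
$$
Sum \eqref{cost} over the regular $s$ with $G(s)>0$, using \eqref{linear} and \eqref{epssum}, and add \eqref{irregular}. In view of \eqref{gain},
$$
2\pi N^2\le CN^2/M+C_MN^{15/8}.
$$
Here $C$ depends only on $\lambda$. We choose $M$ so large that $C/M\le\pi$. Then $N$ is bounded in terms of $\lambda$, and Theorem \ref{fission} is proved. \qed

\section{Further remarks about monopoles}

\subsection{The energy at large charge}

Corollary \ref{best} gives $E(N)$ along the multiples of $N_*$. In fact, finitely many values determine the whole function.

\begin{proposition}
For all sufficiently large $N$,
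$$
E(N)=E(N-N_*)+E(N_*).
$$
In particular, $E(N)-N\,E(N_*)/N_*$ is bounded for $N\geq1$ and eventually periodic.
\end{proposition}

\begin{proof}
In \eqref{decomp} all $k_j\le N_c$. If some $k\ne N_*$ occurs $N_*$ times, replace these terms by $k$ copies of $N_*$. This does not increase the sum, by the choice of $N_*$, and it cannot decrease it, by \eqref{subadd}. We may therefore assume that each $k\ne N_*$ occurs fewer than $N_*$ times. If $N>N_*N_c^2$, then $N_*$ itself must occur, and \eqref{subadd} gives $E(N)\ge E(N_*)+E(N-N_*)$. The opposite inequality is again \eqref{subadd}.
\end{proof}

\subsection{The critical charge}

Theorem \ref{fission} is false for $\lambda=0$. In our proof the positivity of $\lambda$ enters through Lemma \ref{decay}, which confines the non-abelian part of a minimizer to a neighborhood of $O(N)$ points. The constants in that lemma deteriorate as $\lambda\to0$, and we have not tried to make $N_c$ explicit. The expected value $N_c=1$ would imply, by Theorem \ref{exist}, that $E(N)=|N|E(1)$ for all $N$. For each $\lambda>0$ our results reduce this question to finitely many charges, but they do not decide it.

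\end{document}
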